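\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathcal O}
\newcommand{\KK}{\mathcal K}
\newcommand{\la}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\Sha}{\mathrm{III}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\sect}[1]{\bigskip\begin{center}{\Large\bf #1}\end{center}}
\newcommand{\st}[1]{\par\medskip{\bf #1}\quad}
\newcommand{\done}{\hfill$\square$\par\medskip}

\begin{document}
\title{The Distribution of the 2-adic Valuations at $s=1$ of $L$-Series\\ Attached to Elliptic Curves with CM by $\sqrt{-1}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{center}{\Large\bf Abstract}\end{center}

Let $\psi_D$ be the Hecke character of the curve $E_D:\ y^2=x^3-Dx$ over the Gaussian field. For $D$ a product of $n$ distinct primes congruent to $1$ modulo $4$, Qiu and Zhang bounded the $2$-adic valuation of $L(\overline\psi_D,1)/\omega$ below by $(n-1)/2$. We give the best possible bound in each residue class modulo $(1+i)^7$, and we determine the limiting distribution of the valuation. It exceeds that bound by $m$ with natural density
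$$2^{-m}\prod_{j\ge1}(1-2^{1-2j})\prod_{j=1}^m(1-4^{-j})^{-1}.$$
The same law holds when $D$ runs over all Gaussian integers, once the Tamagawa numbers are removed. It comes from a law for the $2$-part of the Tate--Shafarevich group, which we show is distributed as the cokernel of a large random Hermitian matrix over $\Z_2[i]$. All results are unconditional.

\sect{I. Introduction and Statement of Main Results}

Let $K=\Q(i)$, $\la=1+i$ and $\OO=\Z_2[i]$. Write $N$ for the norm and $v_2$ for the $2$-adic valuation with $v_2(2)=1$. The elliptic curves over $K$ with complex multiplication by $\Z[i]$ are
$$E_D:\quad y^2=x^3-Dx,\qquad 0\ne D\in\Z[i].$$
Let $\psi_D$ be the Hecke character of $E_D$, and let $\omega=2.6220575\cdots$ generate the period lattice of $E_1$. We ask which power of $2$ divides the algebraic part of $L(\overline\psi_D,1)$, and how often each power occurs.

In 1997, Zhao [Zhao] obtained a lower bound for this power for certain squares $D$. In 2001, Qiu and Zhang [Qiu-Zh, Theorem 1.2] treated $D=\pi_1\cdots\pi_n$ with distinct primes $\pi_j\equiv1\pmod4$. They proved
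$$v_2\big(L(\overline\psi_D,1)/\omega\big)\ge (n-1)/2,\eqno(1.1)$$
and characterized equality by a function $\delta_n(D)$, defined recursively from sums of values of the Weierstrass $\wp$-function. Nomoto [Nom] proved a bound of this kind with arbitrary exponents.

Burungale and Flach [Bu-Fl] have since proved the Birch and Swinnerton-Dyer formula for $E_D$ when $L(\overline\psi_D,1)\ne0$, and Burungale and Tian [Bu-Ti] proved the rank zero converse theorem. These results turn our question into one about the $2^\infty$-Selmer group $\Sel(D)$ of $E_D/K$. Smith [Smi] found the distribution of such groups in many twist families. His main theorem requires either a module without self-duality or quadratic twists, so it does not cover this family. In 2026, Castillo, de Faveri and Dunn [Ca-Fa-Du] showed that the valuation is finite for a positive proportion of square-free $D$.

Here we find the whole distribution. All densities are natural densities, with $D$ ordered by norm. Put
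$$p_m=2^{-m}\prod_{j\ge1}(1-2^{1-2j})\prod_{j=1}^m(1-4^{-j})^{-1}\qquad(m\ge0).$$
Then $p_0=0.4194\cdots$, $p_1=0.2796\cdots$, $p_2=0.1491\cdots$, and $\sum p_m=1$.

\medskip
(A) First let $D=\pi_1\cdots\pi_n$, with $n\ge1$ distinct primes $\pi_j\equiv1\pmod 4$. These $D$ are equally distributed among eight classes modulo $\la^7$. Define
$$\varepsilon(D)=\begin{cases}0&\text{if } \mathrm{Im}\,D\equiv4\pmod 8\quad\text{(four classes)},\\ 1/2&\text{if } D\equiv5,\ 9\pmod{\la^7},\\ 3/2&\text{if } D\equiv1,\ -3\pmod{\la^7}.\end{cases}$$
Let $\Gamma(D)$ be the graph on $\{1,\dots,n\}$ which joins $j$ and $l$ when $(\pi_j/\pi_l)_2=-1$.

\st{Theorem 1.1.} {\it For these $D$,
$$v_2\big(L(\overline\psi_D,1)/\omega\big)=\frac{n-1}2+\varepsilon(D)+m_0(D),\qquad m_0(D)\in\{0,1,2,\dots,\infty\}.$$
Equality holds in (1.1) if and only if $\mathrm{Im}\,D\equiv4\pmod8$ and $\Gamma(D)$ has an odd number of spanning trees.}

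\st{Theorem 1.2.} {\it In each of the eight classes, and for every $m\ge0$, the $D$ with $m_0(D)=m$ have relative density $p_m$. In particular the bound $(n-1)/2+\varepsilon(D)$ is sharp in every class, and (1.1) is an equality for a proportion $p_0/2=0.2097\cdots$ of the family.}

\medskip
(B) Now let $D$ be any Gaussian integer which is not a square. Let $\Omega_D$ generate the N\'eron lattice of $E_D$, and let $c_v$ be its Tamagawa numbers. Define $m(D)$ by
$$v_2\big(L(\overline\psi_D,1)/\Omega_D\big)=\tfrac12v_2\Big(\prod_vc_v\Big)-1+m(D).\eqno(1.2)$$

\st{Theorem 1.3.} {\it For every $m\ge0$, the $D\in\Z[i]$ with $m(D)=m$ have density $p_m$. The same holds among square-free $D$.}

\st{Theorem 1.4.} {\it Let $H_r$ be a Haar-random Hermitian $r\times r$ matrix over $\OO$, and let $G$ be a finite $\OO$-module. Among all $D$, and among square-free $D$, those with $L(\overline\psi_D,1)\ne0$ and $\Sha(E_D/K)[2^\infty]\cong G$ have density
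$\lim_{r\to\infty}\mathrm{Prob}(\mathrm{coker}\,H_r\cong G)$.}

\medskip
Since $\sum p_m=1$, the value $m=\infty$ has density zero in all these families. We obtain no rate of convergence, and no distribution for fixed $n$.

Theorem 1.1 is a short deduction from [Bu-Fl], [Bu-Ti] and a first descent. The description of this descent by a graph is due to Kling and Savoie [Kl-Sa]. The main results are Theorems 1.2--1.4.

Their proof follows the strategy of Smith. We cut the family into boxes, fix the first descent, and vary a few primes, so that the highest digit of the descent is governed by a Frobenius element. We express the digits by Milnor invariants of primes, as in the work of Morishita [Mor]. We also use the moment method of Heath-Brown [HB], and the view of a Selmer group as an intersection of isotropic subspaces ([Po-Ra], and [Shu] for complex multiplication). Random Hermitian cokernels were studied by Lee [Lee].

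The main difficulty lies on the diagonal. For cubic twists, Xu [Xu] controls a diagonal entry by showing that two equal contributions add up to a unit modulo $3$. At the prime $2$ they cancel, and the next digit must be computed. Moreover, when $\varepsilon(D)=3/2$ the class of $i$ survives the first descent for every $D$, a situation which [Smi] excludes. Lemmas 5.2 and 5.3 deal with these two points.

\sect{II. 2-Valuations of $L$-series and the First Descent}

We start from the following result. Here $|G|_K$ is the order ideal of a finite $\Z[i]$-module $G$, and $C_v$ is the group of rational components at $v$, of order $c_v$.

\st{Proposition A} ([Bu-Fl, Theorem 1.1], [Bu-Ti, Theorem 1.1]). {\it If $L(\overline\psi_D,1)\ne0$, then $E_D(K)$ and $\Sha(E_D/K)$ are finite, and $L(\overline\psi_D,1)/\Omega_D$ lies in $K$ and generates the ideal $|\Sha(E_D/K)|_K\prod_v|C_v|_K/\#E_D(K)$. If $\Sel(D)$ is finite, then $L(\overline\psi_D,1)\neq0$.}

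\medskip
For $D$ not a square, $E_D(K)[2^\infty]$ is a cyclic $\OO$-module which does not contain $E_D[2]$, so it has order $2$. As $v_2(|G|_K)=\frac12v_2(\#G)$, we get
$$\#\Sel(D)=4^{m(D)},\eqno(2.1)$$
where both sides may be infinite. A finite $\Sel(D)$ equals $\Sha(E_D/K)[2^\infty]$, whose order is a square by Cassels' theorem. So $m(D)\in\{0,1,\dots,\infty\}$.

Let $\Sigma(D)\subset K^\times/K^{\times2}$ be the Selmer group of the isogeny $\la$. Its local condition $\ell_v$ is the image of $E_D(K_v)$ under $(x,y)\mapsto x$, $(0,0)\mapsto-D$. This is a maximal isotropic subspace for the Hilbert symbol $(\ ,\ )_v$, which we write additively. If $v$ is odd and $v(D)$ is odd, then $\ell_v=\langle D\rangle$. We have $\Sel(D)[\la]=\Sigma(D)/\langle D\rangle$.

A prime $\pi$ is {\it primary} if $\pi\equiv1\pmod{\la^3}$. For distinct primary primes write $(\pi_j/\pi_l)_2=(-1)^{a_{jl}}$, so that $a_{jl}=a_{lj}\in\F_2$. A unit of $\OO$ is a square exactly when it is $\equiv\pm1\pmod{\la^5}$, and a fourth power exactly when it is $\equiv1\pmod{\la^7}$.

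\st{Proof of Theorem 1.1.} Write $D=1+4\delta$. Put $(t,\delta')=(1-i,\delta)$ if $\la\mid\delta$, and $(t,\delta')=(1+i,\delta+1)$ otherwise. The substitution $x\mapsto x+i$, $y\mapsto y+x+t$ gives
$$a_1=2,\quad a_2=3i-1,\quad a_3=2t,\quad a_4=-4(1+\delta)-2t,\quad a_6=-4i\delta'.$$
These have $\la$-adic orders $2,1,3,3$ and at least $5$. Tate's algorithm [Sil, IV.9] ends at type $I_2^*$ with the polynomial $X^2+X+\delta'/\la$. Hence $c_\la=4$ if $8\mid\mathrm{Im}\,D$, and $c_\la=2$ otherwise. At $\pi_j$ the type is $III$ and $c_{\pi_j}=2$. The equation is minimal, so $\Omega_D=\omega/\sqrt[4]D$ and
$$v_2\big(L(\overline\psi_D,1)/\omega\big)=\tfrac12\big(n-2+v_2(c_\la)\big)+m(D).\eqno(2.2)$$

There is a point of $E_D(K_\la)$ with $x=5\la^{-2}$. So $\ell_\la$ contains the unramified class $5$, and with it every $\pi_j$. By isotropy, $\ell_\la$ consists of classes of units.

Next, $i\in\ell_\la$ if and only if $(z^4+D)/2$ is a square for some $z\in K_\la^\times$. If $z$ is not a unit, this number lies in the class of $i$ or $5i$. If $z$ is a unit, it is $\equiv1+2\delta\pmod{\la^5}$. Therefore
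$$i\in\ell_\la\iff D\equiv1,\ -3\pmod{\la^7}.\eqno(2.3)$$

Also $i$ is a square modulo each $\pi_j$. So $\Sigma(D)$ consists of the classes $i^e\prod\pi_j^{w_j}$ with $\sum_{l\ne j}a_{jl}(w_j+w_l)=0$ for all $j$, where $e=1$ is allowed exactly in the case (2.3). In that case $m(D)\ge1$, and we put $m_0(D)=m(D)-1$. Otherwise we put $m_0(D)=m(D)$. Now (2.2) is the stated formula.

Outside the case (2.3), $m(D)=0$ if and only if the Laplace matrix of $\Gamma(D)$ has rank $n-1$ over $\F_2$. The matrix-tree theorem gives the criterion. \done

\sect{III. Selmer Groups and Hermitian Matrices}

Let $\chi$ be the $2$-adic cyclotomic character of $K$, so $\chi\equiv1\pmod4$. Fix a generator of $\Z_2(1)$. For each finite place $v$, fix a decomposition group and let $G_v$ be its maximal pro-$2$ quotient. It has a minimal presentation by a free pro-$2$ group $F_v$ and one relator $r_v$. The group $F_\la$ has four generators. For odd $p$ we take an inertia generator $x_p$ and a Frobenius element $y_p$ fixing the square root of the primary generator of $p$. Then
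$$r_p=x_p^{Np}y_px_p^{-1}y_p^{-1}.$$

For a finite set $S$ of odd primes, let $G_S$ be the Galois group of the maximal pro-$2$ extension of $K$ unramified outside $S\cup\{\la\}$. Since $K$ has class number one, class field theory gives the following.

\st{Lemma B} ([NSW, \S7.5, (8.3.11), (10.4.8)]). {\it The local invariants identify $H^2(G_v,\mu_{2^j})$ with $\Z/2^j$, and $H^2(G_S,\mu_{2^j})$ with the vectors of sum zero in $(\Z/2^j)^{S\cup\{\la\}}$.}

\medskip
Every class in $H^2(G_v,\mu_{2^j})$ is the transgression of an equivariant homomorphism $\nu$ from the normal closure of $r_v$ to $\mu_{2^j}$. As $\nu$ is determined by $\nu(r_v)$, counting shows that transgression is bijective. This has two consequences.

First, every cocycle $F_v\to\Z_2(\chi)$ vanishes on $r_v$. In particular $r_v\in F_v^4[F_v,F_v]$. By [NSW, (3.9.13)], the Fox derivatives then satisfy
$$\partial r_v/\partial g\equiv\sum_{g'}c(g,g')(g'-1)\eqno(3.1)$$
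modulo the square of the maximal ideal of $\Z_2[[F_v]]$. Here $g,g'$ are generators of $F_v$, and $c$ is the invertible matrix of the Hilbert symbol in the dual basis.

Second, $\nu(r_v)$ is the local invariant, up to a unit of $\Z_2$ independent of $j$. We replace $x_p$ and $r_\la$ by unit powers so that these units become $1$.

Fix $u_1,u_2\in G_\la$ dual to the Kummer characters of $i$ and $\la$. By Kummer theory, $u_1,u_2$ and the $x_p$ $(p\in S)$ generate $G_S$ minimally. Let $F_S$ be the free pro-$2$ group on these letters. Let $\Phi_S$ be the free pro-$2$ product of the $F_v$, $v\in S\cup\{\la\}$. Order the odd primes by norm, breaking ties once and for all, and put $r_S=r_\la\prod_{p\in S}r_p\in\Phi_S$.

\st{Lemma 3.1.} {\it There are surjections $\iota_S:\Phi_S\to F_S$ which lift the maps $G_v\to G_S$ and satisfy $\iota_S(x_p)=x_p$ and $\iota_S(r_S)=1$. They can be chosen so that, for $S\subset S'$, the map $\iota_S$ is obtained from $\iota_{S'}|\Phi_S$ by setting $x_p=1$ for $p\notin S$.}

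\st{Proof.} We use successive approximation, as in Labute's treatment of Demushkin groups [Lab]. Drop the index $S$. Put $R_1=R=\ker(F\to G_S)$ and $R_{j+1}=R_j^2[R_j,F]$. Put $N_1=R_2$ and $N_j=[R_{j-1},F]R_{j+1}$ for $j\ge2$.

Let $\iota$ be any lift. It is surjective, because $R$ lies in the Frattini subgroup. By Lemma B with $j=1$, the $\iota(r_p)$, $p\in S$, generate $R$ as a normal subgroup. Squaring maps $R_j/N_j$ onto $R_{j+1}/N_{j+1}$, so the $\iota(r_p)^{2^{j-1}}$ span $R_j/N_j$.

Lemma B also gives equivariant homomorphisms $\nu_p:R\to\mu_{2^j}$ with value $1$ on $\iota(r_p)$, value $-1$ on $\iota(r_\la)$, and value $0$ on the other relators. They vanish on $\iota(r)$. They vanish on $N_j$, since $\chi\equiv1\pmod4$. Hence $\iota(r)\in R_j$ implies $\iota(r)\in N_j$. In particular $\iota(r)\in R_2$.

Suppose that $\iota(r)\in N_j$ with $j\ge2$. The group $R_{j-1}/R_{j+1}$ is abelian, and is killed by the square of the maximal ideal of $\Z_2[[F]]$. Multiply the image of each generator $g$ by some $s_g\in R_{j-1}$. By (3.1), this changes $\iota(r)$ by $\prod[s_g,\iota g']^{c(g,g')}$ modulo $R_{j+1}$. Since $c$ is invertible and $\iota$ is onto, every element of $N_j/R_{j+1}$ arises in this way. So we can arrange $\iota(r)\in R_{j+1}$.

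In the limit $\iota(r)=1$. Composing with the automorphism of $F$ that fixes $u_1,u_2$ and sends $\iota(x_p)$ to $x_p$, we get $\iota(x_p)=x_p$. Finally, the sets of such $\iota_S$ are compact and non-empty. They form an inverse system, because $r_p=1$ when $x_p=1$. So the inverse limit is non-empty. \done

Let $D$ have an odd prime factor of exponent one, and let $S$ be its set of odd prime factors. The Tate module $T_2E_D$ is $\OO(\rho)$ for a character $\rho:G_S\to\OO^\times$ with $\bar\rho\rho=\chi$. Let $V$ be the module of cocycles $\phi:\Phi\to\OO(\rho)$. It is free, with basis $g^*$ dual to the generators $g$ of $\Phi$, and $V/\la V=\bigoplus_vK_v^\times/K_v^{\times2}$. The cocycle $\beta=(\rho-1)/\la$ reduces to the class of $D$, so it is primitive.

Since $\Phi$ is free, for $\phi,\psi\in V$ there is a continuous $\gamma:\Phi\to\OO$ with
$$\gamma(gg')=\gamma(g)+\chi(g)\gamma(g')+\overline{\rho(g)\psi(g')}\,\phi(g).$$
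It is unique up to a $\chi$-cocycle. So $h(\phi,\psi)=\gamma(r)$ is a well-defined sesquilinear form. The function $\gamma_{\phi,\psi}+\overline{\gamma_{\psi,\phi}}-\bar\psi\phi$ is a $\chi$-cocycle, and for $\psi=\rho-1$ we may take $\gamma=\bar\rho\phi$. Therefore
$$h(\phi,\psi)+\overline{h(\psi,\phi)}=\overline{\psi(r)}\,\phi(r),\qquad h(\phi,\la\beta)=\phi(r).\eqno(3.2)$$

Expanding $r$ gives $h(\phi,\psi)=\sum_v\gamma(r_v)+\sum_{v<v'}\overline{\psi(r_{v'})}\phi(r_v)$, and $\phi(r_v),\psi(r_v)\in\la\OO$. So $h$ reduces modulo $\la$ to the sum of the Hilbert symbols, which is perfect and alternating. Moreover
$$h(y_p^*,\psi)\equiv\psi(x_p)\ (\mathrm{mod}\ \la),\qquad h(g^*,g'^*)\equiv0\ (\mathrm{mod}\ \la^2)\ \text{ for $g,g'$ at different places}.\eqno(3.3)$$

Let $\mathcal U\subset V$ consist of the $\phi\iota$, where $\phi$ is a cocycle on $F$. It is a direct summand of half rank. It is isotropic, because $\gamma$ can be chosen on $F$ and $\iota(r)=1$.

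Let $\mathcal L=\bigoplus\mathcal L_v$, where $\mathcal L_v$ consists of the cocycles on $G_v$ whose class comes from the $2$-adic completion of $E_D(K_v)$. The quotient of $H^1(G_v,\OO(\rho))$ by these classes is torsion-free, so $\mathcal L_v$ is a direct summand. It has rank $2$ for $v=\la$ and rank $1$ otherwise. It contains $\beta|F_v$ and reduces to $\ell_v$. By Tate local duality, $\mathcal L$ is isotropic.

By (3.2), $h$ induces a perfect skew-Hermitian form on $\mathbf V=\{\phi:h(\phi,\beta)=0\}/\OO\beta$. The images $\mathbf U,\mathbf L$ of $\mathcal U,\mathcal L$ are maximal isotropic.

Put $\mathcal W=K_\la/\OO$. A cocycle $F\to\mathcal W(\rho)$ whose pull-back lies in $\mathcal L\otimes\mathcal W$ kills the relators, so it is a Selmer cocycle of $G_S$. All Selmer cocycles arise in this way, and the coboundaries form $\beta\otimes\mathcal W$. Hence
$$\Sel(D)=(\mathbf U\otimes\mathcal W)\cap(\mathbf L\otimes\mathcal W).\eqno(3.4)$$

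Call a basis $(e_\mu,f_\mu)$ of $\mathbf V$ {\it adapted} if
\begin{itemize}
\item the $e_\mu$ span $\mathbf L$, $h(f_\mu,f_\nu)=0$ and $h(f_\mu,e_\nu)=\delta_{\mu\nu}$;
\item for a subset $I$ of the indices, the $e_\mu$ with $\mu\in I$ reduce to a basis of $\Sigma(D)/\langle D\rangle$.
\end{itemize}
Adapted bases exist modulo $\la$, and each of them lifts. Indeed, first lift it so that $e_\mu\in\mathbf L$ and $h(f_\mu,e_\nu)=\delta_{\mu\nu}$. The diagonal values $h(f_\mu,f_\mu)$ lie in $2i\Z_2=(\la-\bar\la)\Z_2$. So $h(f_\mu,f_\nu)=c_{\mu\nu}-\bar c_{\nu\mu}$ with $c_{\mu\nu}\in\la\OO$, and we replace $f_\mu$ by $f_\mu+\sum c_{\mu\nu}e_\nu$.

The span $\mathbf N$ of the $f_\mu$ $(\mu\in I)$ and the $e_\mu$ $(\mu\notin I)$ is isotropic. It is a complement of $\mathbf U$: modulo $\la$, an element of both is orthogonal to the $e_\mu$ $(\mu\in I)$, so it lies in $\mathbf L$, and so it is zero. Let $P$ be the projection onto $\mathbf U$ along $\mathbf N$. Define an $I\times I$ matrix $H$ by
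$$Pe_\mu\equiv e_\mu+\sum_{\nu\in I}H_{\mu\nu}f_\nu\quad\text{modulo }\langle e_\nu:\nu\notin I\rangle.$$

\st{Lemma 3.2.} {\it The matrix $H$ is Hermitian and divisible by $\la$, and $\Sel(D)\cong\{t\in\mathcal W^I:tH=0\}$. In the same way, an adapted basis modulo $2^M$ gives a Hermitian matrix over $\OO/2^M$ with kernel $\Sel(D)[2^M]$.}

\st{Proof.} For $\mu,\nu\in I$ we have $0=h(Pe_\mu,Pe_\nu)=H_{\mu\nu}-\overline{H_{\nu\mu}}$ and $Pe_\mu\equiv e_\mu\pmod\la$. An element of (3.4) is fixed by $P$, so it is $\sum_{\mu\in I}t_\mu Pe_\mu$ for a unique $t$. Such a sum lies in $\mathbf L\otimes\mathcal W$ exactly when $tH=0$. \done

\sect{IV. Distribution of the First Descent}

Let $A$ and a set of primes $\mathcal P$ be of one of two kinds:
\begin{itemize}
\item $0\ne A\in\Z[i]$, and $\mathcal P$ consists of the primary primes not dividing $A$;
\item $A=1$, and $\mathcal P$ consists of the primes $\equiv1\pmod4$.
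\end{itemize}
Put $Q=\la^7A$. A {\it family} is the set of $D=Ad$, where $d=\pi_1\cdots\pi_n$ runs over the products of distinct primes of $\mathcal P$ in one class modulo $Q$. For $v\mid2A$, the curve $E_D/K_v$ is constant in a family. The two families of the second kind with $d\equiv1,-3$ are called {\it exceptional}.

Let $U_0$ be the group of $2A$-units modulo squares. Let $U_1$ consist of those which lie in $\ell_v$ for all $v\mid2A$ and are squares modulo every prime of $\mathcal P$. By Section II, $U_1=\langle i\rangle$ in an exceptional family. Otherwise $U_1=1$. Put $\Sigma_0=\langle D\rangle U_1$ and $s=\dim\Sigma(D)/\Sigma_0$.

We need two standard analytic facts. Here $d_k$ denotes the absolute discriminant.

\st{Lemma C} ([Sta, Lemma 3], [Iw-Ko, Theorems 5.13 and 5.35]). {\it Let $k\ne\Q$ be a number field.

(1) The function $\zeta_k$ has at most one zero, counted with multiplicity, in $(1-1/(4\log d_k),1)$.

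(2) Let $\eta\ne1$ be a Hecke character of $k$ of finite order and conductor $\mathfrak f$, with $\log(d_kN\mathfrak f)\le\sqrt{\log t}$. Then $\sum_{N\mathfrak p\le t}\eta(\mathfrak p)\ll t^{b}+te^{-c\sqrt{\log t}}$, where $b$ is the largest real zero of the $L$-series of $\eta$. The constants depend only on $[k:\Q]$.}

\medskip
Fix a family and an integer $M\ge2$. Let $X\to\infty$ and put $\Lambda=\log\log X$. Call a prime {\it small} if its norm is at most $e^{\Lambda^3}$. Cut the remaining range of norms into intervals $(t,(1+\Lambda^{-2})t]$.

A {\it box} is a subset $\mathcal B=\mathcal X_1\times\dots\times\mathcal X_n$ of the family. Each $\mathcal X_j$ is either one small prime, or the set of all primes of $\mathcal P$ in one interval and one class modulo $Q$. The small primes and the intervals are distinct and in increasing order. In the second case $\#\mathcal X_j\asymp t/(\Lambda^2\log t)$.

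The index $j$ is {\it large} if $t>e^{\Lambda^{10}}$. It has {\it level} $z\in\{1,\dots,2M\}$ if
$$4^{z-2M-1}\Lambda\le\log\log t\le\tfrac32\cdot4^{z-2M-1}\Lambda.$$

\st{Lemma 4.1.} {\it All but a proportion $o(1)$ of the members with $Nd\le X$ lie in boxes which are contained in $\{Nd\le X\}$ and are {\rm good}, in the following sense.

(1) We have $n\le\Lambda^{5/4}$, and at most $\Lambda^{1/2}$ indices are not large. For each level and each class of $\mathcal P$ modulo $Q$, there are $\gg\Lambda$ indices of that level and class.

(2) Up to $O(e^{-c\Lambda^3})$ in total variation, the $a_{jl}$ with $j<l$ and $l$ large are uniformly distributed on the box, independently of each other and of the remaining symbols.}

\st{Proof.} By the Selberg--Delange method, the number of members is asymptotic to $cX$ or $cX/\sqrt{\log X}$, according to the kind. The constant $c$ does not depend on the class modulo $Q$.

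So the proportion of $d$ divisible by a given $\mathfrak d$ is $O(1/N\mathfrak d)$ if $N\mathfrak d\le\sqrt X$, and is always $O(\sqrt{\log X}/N\mathfrak d)$. It is asymptotic to $1/N\mathfrak d$ if $\mathfrak d$ is a product of one or two distinct primes of $\mathcal P$ in the ranges of the levels. Over one interval, $\sum1/N\pi\ll1/(\Lambda^2\log t)$.

First moments now show that almost no $d$ has two prime factors in one interval, and they give the upper bounds in (1). Chebyshev's inequality gives the lower bounds. Boxes which cross $Nd=X$ are negligible, since $(1+\Lambda^{-2})^n\to1$.

For (2), note that $2^{n^2}\le e^{\Lambda^{5/2}}$. By Fourier inversion it suffices to show that a product of distinct symbols $(\pi_l/\pi_j)_2$, in which some large $l$ occurs, has mean $O(e^{-c\Lambda^3})$.

Suppose first that it contains a symbol with $j<l$, $l$ large and $\pi_j$ not small. Fix the other primes. We get a sum $\mathcal S=\sum\alpha_\pi\alpha'_{\pi'}(\pi'/\pi)_2$ with bounded coefficients, over $N\pi\le t$ and $N\pi'\le t'$, where $e^{\Lambda^3}\le t\le t'$. By periodicity, a non-trivial character modulo $\pi_1\pi_2$, with $N\pi_1,N\pi_2\le t$, has sum $O(tt'^2)$ over $Nz\le t'^4$. The inequalities of H\"older and Cauchy give, for some $|\alpha''_\pi|\le1$,
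$$|\mathcal S|^4\ll t^3\sum_{Nz\le t'^4}\Big|\sum_\pi\alpha''_\pi(z/\pi)_2\Big|\ll t^3t'^2\,(tt'^4+t^3t'^2)^{1/2}.$$
So $\mathcal S\ll t^{7/8}t'$, which is enough.

Otherwise the product depends on some large $\pi_l$ through $(\mathfrak d/\pi_l)_2$. Here $\mathfrak d\ne1$ is a product of small primes of the box, and $\log N\mathfrak d\le\Lambda^{17/4}$. Detect the class of $\pi_l$ by ray class characters modulo $Q$. Lemma C(2) gives the bound, unless one of the resulting characters has a real zero above $1-\Lambda^{-6}$. By Lemma C(1), applied to the field cut out by two such characters, this happens for at most one $\mathfrak d$ of this size. Its norm tends to infinity with $X$, so we may discard the $d$ divisible by it. \done

A {\it class} of a good box is a subset on which all the $a_{jl}$ have prescribed values. A {\it chain} is a sequence of indices of levels $1,\dots,2M$, whose primes are $\equiv1\pmod Q$, and with $a_{jl}=0$ for any two of them.

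For elements $\alpha_\nu\in U_0\prod\pi_j^{w_\nu(j)}$, $1\le\nu\le t$, put $W_j=(w_\nu(j))_\nu\in\F_2^t$. Call the tuple $(\alpha_\nu)$ {\it rich} if every sequence of $2M$ vectors of $\F_2^t$ occurs as $(W_j)$ along some chain. Call a class {\it rich} if a rich tuple represents a basis of $\Sigma(D)/\Sigma_0$.

\st{Lemma 4.2.} {\it Uniformly in good boxes, the law of $s$ tends to the limiting law of the corank of a large uniform symmetric matrix over $\F_2$. Moreover, all but a proportion $o(1)$ of a good box lies in rich classes.}

\st{Proof.} Choose $\lfloor\Lambda^{1/2}\rfloor$ disjoint sequences of indices of levels $1,\dots,2M$ and of class $1$ modulo $Q$. Call their members, and the indices which are not large, {\it frozen}. Call the other indices {\it free}. There are $o(n)$ frozen indices.

Condition on the symbols between frozen indices. With probability $1-o(1)$, at least $\Lambda^{1/3}$ of our sequences are chains. By Lemma 4.1(2) we may treat the other symbols as independent and uniform, because the counts below are at most $2^{O(n)}$.

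Fix $t$. We count the tuples $(\alpha_1,\dots,\alpha_t)$ in $\Sigma(D)$ which are independent modulo $\Sigma_0$. The group $U_0$ is maximal isotropic in $\bigoplus_{v\mid2A}K_v^\times/K_v^{\times2}$. So, by reciprocity, the cokernel of
$$U_0\times\langle\pi_1,\dots,\pi_n\rangle\longrightarrow\bigoplus_{v\mid2A}(K_v^\times/K_v^{\times2})/\ell_v$$
is dual to $U_1$. Hence $(2^n\#U_1)^t$ tuples satisfy the conditions at $2A$. The remaining conditions are $Y_j=0$ for all $j$, where
$$Y_j=\big((\alpha_\nu,D)_{\pi_j}\big)_\nu=\sum_{l\ne j}a_{jl}(W_j+W_l)+\text{a constant}.$$

Suppose first that the $W_l$ with $l$ free take all values in $\F_2^t$. Then $(Y_j)$ is uniform on a coset of a subspace. The annihilator of that subspace consists of the $(\xi_j)$ with $(\xi_j+\xi_l)\cdot(W_j+W_l)=0$ for all $j$ and all free $l$. These equations force $\xi_j$ to depend only on $W_j$. They then force $\xi_j=\xi+CW_j$, with $C$ an alternating matrix.

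The corresponding linear forms in $(Y_j)$ are spanned by
$$\sum_j(\alpha_\nu,D)_{\pi_j}\qquad\text{and}\qquad\sum_j\big(w_\mu(j)Y_{j\nu}+w_\nu(j)Y_{j\mu}\big)=\sum_j(\alpha_\mu,\alpha_\nu)_{\pi_j}.$$
They vanish, by reciprocity and the isotropy of the $\ell_v$ for $v\mid 2A$. So the tuple lies in $\Sigma(D)$ with probability $2^{-tn+t+\binom t2}$. These tuples contribute $(2\#U_1)^t2^{\binom t2}+o(1)$ to the mean. Those which are not rich number $o(2^{tn})$, so they contribute $o(1)$.

For any other tuple, let $t'$ be the dimension of the affine span of the $W_l$ with $l$ free. Take $t'+1$ free indices which span it. The symbols joining them to the other free indices bound the probability by $2^{-t'n+o(n)}$. There are three possibilities.
\begin{itemize}
\item If $t'=t$, there are at most $(2^t-1)^n2^{o(n)}$ tuples.
\item If $t'<t$ and some frozen $W_l$ is outside the span, there are at most $2^{t'n+o(n)}$ tuples. The symbols joining $l$ to the free indices gain a further factor $2^{-n+o(n)}$.
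\item If $t'<t$ and all $W_l$ are in the span, a non-empty product of the $\alpha_\nu$ lies in $\langle D\rangle U_0$. Since $U_0\cap\Sigma(D)=U_1$, such a tuple is not counted.
\end{itemize}
So the other tuples contribute $o(1)$.

Thus the mean number of independent $t$-tuples in $\Sigma(D)/\Sigma_0$ tends to $2^{\binom t2}$. The same holds in the kernel of a symmetric $r\times r$ matrix, since an independent $t$-tuple imposes $tr-\binom t2$ conditions. With Gaussian binomial coefficients,
$$1_{s=s_0}=\sum_{t\ge s_0}(-1)^{t-s_0}2^{\binom{t-s_0}2}\binom t{s_0}_2\binom st_2,$$
and the partial sums are alternately upper and lower bounds. The limiting mean of the $t$-th term is $O(2^{-t})$. So both limiting laws exist and agree. The case $t=1$ shows that $s$ is bounded in probability, and the assertion on rich classes follows. \done

\sect{V. Equidistribution of the Hermitian Matrices}

Fix a rich class $\mathcal R$ in a good box $\mathcal B$, with a rich tuple $\alpha_1,\dots,\alpha_s$. Constants may depend on the family, on $M$ and on $s$. Put $I=\{1,\dots,s\}$. In an exceptional family, adjoin to $I$ an index $0$ with $\alpha_0=i$. For the other families, statements about the index $0$ are to be ignored.

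Write $x_j,y_j$ for $x_{\pi_j},y_{\pi_j}$, and $u$ for $u_1$. This identifies the groups $\Phi$, and the groups $F$, of all $D\in\mathcal B$. Modulo $\la$, the data $V,h,\beta,\mathcal U,\mathcal L$ are constant on $\mathcal R$. Fix an adapted basis modulo $\la$ with $e_\mu=\alpha_\mu$ for $\mu\in I$.

We have $\rho=\rho_A\chi_1\cdots\chi_n$, where $\rho_A$ belongs to $E_A$ and $\chi_j$ is a quartic Kummer character of $\pi_j$. Let $M'$ be sufficiently large in terms of $M$. The {\it type} of $D$ is the list, modulo $2^{M'}$, of the $N\pi_j$ and of the values of $\rho_A,\chi_1,\dots,\chi_n$ on the generators of $\Phi$ and $F$.

The type determines the class. It also determines $V,h,\beta,\mathcal L$ modulo $2^M$, because $\mathcal L_{\pi_j}$ is spanned by the restriction of $\beta$. For each type in $\mathcal R$, choose one adapted basis modulo $2^M$ lifting the fixed one. Lemma 3.2 then gives a matrix $H(D)$ for every $D\in\mathcal R$.

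Let $\KK_0$ be the group of Hermitian $I\times I$ matrices over $\OO$ which are divisible by $\la$. Modulo $2^{M-1}$ the diagonal of $H(D)$ is rational, so $H(D)$ is congruent to an element of $\KK_0$.

\st{Proposition 5.1.} {\it Let $\xi$ be a non-trivial character of $\KK_0$ which is trivial on matrices divisible by $2^{M-1}$. Then
$$\sum_{D\in\mathcal R}\xi(H(D))\ll\#\mathcal B\cdot\exp\big(-(\log X)^c\big)\qquad\text{for some }c>0.$$}

\st{The variable primes.} For $k\ge1$, define $\KK_k\subset\KK_0$ by
$$\la^k\mid H_{\mu\nu},\qquad\la^{k+1}\mid H_{\nu\nu},\qquad\la^{k+1}\mid H_{0\nu},\qquad\la^{k+3}\mid H_{00}\qquad(\mu,\nu\ge1,\ \mu\ne\nu).$$
The quotient $\KK_k/\KK_{k+1}$ has one summand of order at most $2$ for each position on or above the diagonal. For $k=0$ only row $0$ contributes. For even $k\ge2$ the diagonal does not contribute.

Let $k\le 2M-3$ be the largest integer such that $\xi$ is non-trivial on $\KK_k$. Say that $\xi$ {\it sees} a position if it is non-trivial on that summand. Take the first line of the following table that applies. In it, $\nu,\nu'\ge1$ are distinct.
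$$\begin{array}{c|c|c|c}
\text{Case}&\xi\text{ sees}&\text{non-zero exponents on }J&e\\\hline
1&(0,0)&\text{none}&2\ \ (\text{but }1\text{ if }k=0)\\
2&(0,\nu)&w_\nu(a)&1\\
3&(\nu,\nu)&w_\nu(a),\ w_\nu(b)&0\\
4&(\nu,\nu')&w_\nu(a),\ w_{\nu'}(b)&0
\end{array}$$
By richness, there is a subset $J$ of a chain, with $k+2$ elements of which $a>b$ are the largest, such that the non-zero $w_\mu(j)$ with $j\in J$ are exactly those listed.

The function $q(v)=h(Pv,v)$ is a quadratic form on $\mathbf V/\la$ with polar form $h$. In Cases 1 and 3 we may assume that
$$q(y_a^*+y_b^*)=0.\eqno(5.1)$$
Indeed, give the last three indices of the chain the same exponents. The three vectors $y_j^*+y_l^*$ formed from them are mutually orthogonal and have sum zero. So $q$ vanishes on one of them.

The primes $\pi_j$, $j\in J$, are fourth powers in $K_\la$. So the Kummer character of $\pi_j$ is the exponent sum of $x_j$ modulo $2$. By reciprocity, $i$ and $\la$ are fourth powers modulo $\pi_j$. Hence, for distinct $j,l\in J$,
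$$\text{in }\iota(y_j)\text{ the exponent sum of }x_l\text{ is even, and that of }u\text{ is divisible by }4.\eqno(5.2)$$
The first statement holds on $\mathcal R$, and the second on all of $\mathcal B$.

\st{Cells.} Fix the primes $\pi_j$ with $j\notin J$. We use the Magnus expansion $g\mapsto1+T_g$ of $F$ in non-commuting variables, with $T_j=T_{x_j}$. The coefficient of a word $\tau$ in a series $Z$ is written $Z[\tau]$.

Record the type of $D$. For each generator $g$ of $\Phi$ and each word $\tau$ of length at most $M'$, record also $\iota(g)[\tau]$ modulo $2^{M'}$, provided that some $l\in J$ is neither the index of $g$ nor that of a letter of $\tau$. A {\it cell} is a set on which the recorded data have prescribed values. There are at most $\exp(\Lambda^{O(1)})$ cells, and each is contained in $\mathcal R$ or disjoint from it.

By Lemma 3.1, each recorded coefficient is independent of one of the primes $\pi_l$, $l\in J$. So is each entry of the type, except for $(\pi_b/\pi_a)_4=(\pi_a/\pi_b)_4$ when $k=0$.

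A {\it test word} of {\it weight} $w$ consists of each $T_l$, $l\in J\setminus\{a\}$, exactly once, and of $w$ letters $T_u$. Let $\theta_0,\theta_1,\theta_2$ be the sums modulo $2$ of the coefficients of the following test words:
\begin{itemize}
\item for $\theta_0$, those of weight $0$ which end in $T_b$;
\item for $\theta_1$, those of weight $1$ which end in $T_u$;
\item for $\theta_2$, those of weight $2$ of the form $\tau_2T_uT_u\tau_1$ with $T_b$ in $\tau_2$.
\end{itemize}

\st{Variation in a cell.} Let $D,D'$ lie in one cell of $\mathcal R$, with maps $\iota,\iota'$ and projections $P,P'$. We compute modulo $2^M$. For cocycles $\phi,\psi$ on $F$ put
$$\delta\phi=\phi\iota'-\phi\iota,\qquad B(\phi,\psi)=h(\phi\iota',\psi\iota)=h(\delta\phi,\psi\iota).$$
Choose $\phi_\mu$ reducing to $\alpha_\mu$, such that $\phi_\mu\iota$ represents $Pe_\mu$. The matrix $\Delta=H(D')-H(D)$ has entries $h(P'e_\mu,Pe_\nu)$, and $P'e_\mu=\phi_\mu\iota'-P'\delta\phi_\mu$. Since both versions of $\mathcal U$ are isotropic, we get
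$$\Delta_{\mu\nu}=B(\phi_\mu,\phi_\nu)+h(P'\delta\phi_\mu,\delta\phi_\nu),\qquad B(\phi,\psi)-\overline{B(\psi,\phi)}=-h(\delta\phi,\delta\psi).\eqno(5.3)$$

A cocycle is evaluated on a Magnus expansion by the rule
$$T_{g_1}\cdots T_{g_t}\longmapsto(\rho(g_1)-1)\cdots(\rho(g_{t-1})-1)\,\phi(g_t).$$
Each factor $\rho(g)-1$ is divisible by $\la$, and exactly once if $g=x_j$. Only unrecorded coefficients contribute to $\delta\phi$.

For distinct $j,l\in J$, let $\ep_{jl}\in\{0,1\}$ be the parity of $\sum_\tau(\iota'y_j-\iota y_j)[\tau T_l]$, where $\tau$ runs over the orderings of $J\setminus\{j,l\}$. Define $\ep_{ju}$ in the same way, with $\tau T_u$ and the orderings of $J\setminus\{j\}$. Thus $\ep_{ab}$ and $\ep_{au}$ are the changes in $\theta_0(\iota y_a)$ and $\theta_1(\iota y_a)$.

Let $\kappa_j,\kappa_u$ be the cocycles on $F$ dual to the generators $x_j,u$. Counting letters gives, with sums over $J$,
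$$\delta\phi\equiv\la^k\sum_{j\ne l}\ep_{jl}\,\phi(x_l)\,y_j^*\pmod{\la^{k+1}},\qquad\delta\kappa_u\equiv\la^{k+1}\sum_j\ep_{ju}\,y_j^*\pmod{\la^{k+2}},\eqno(5.4)$$
$$\delta\phi\in\la^{k+1}\sum_j\OO y_j^*+\la^{k+2}V\qquad\text{if }\la\mid\phi(x_l)\text{ for all }l\in J.\eqno(5.5)$$

The next lemma computes a diagonal term by means of $\iota(r)=\iota'(r)=1$. It uses three elementary facts about a multilinear Lie polynomial over $\F_2$ (see [Reu]).
\begin{itemize}
\item[(L1)] It is invariant under reversal of words.
\item[(L2)] It is determined by the coefficients of the words which begin with any chosen one of its letters.
\item[(L3)] In degree at least $2$, its coefficients have sum zero. In degree at least $3$, so do the coefficients of the words in which one chosen letter precedes another.
\end{itemize}

\st{Lemma 5.2.} {\it Let $x=j\in J$ and $J'=J\setminus\{j\}$, or let $x=u$ and $J'=J$. If $|J'|\ge3$, then $B(\kappa_x,\kappa_x)\equiv0\pmod{\la^{|J'|+1}}$. If $|J'|=2$, then $B(\kappa_x,\kappa_x)\equiv2\ep_{lx}\pmod{\la^3}$ for both $l\in J'$.}

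\st{Proof.} Put $Y=T_x$. Take Magnus expansions modulo $2$ in the letters $Y$ and $T_l$ $(l\in J')$ only. Discard the words with a repeated $T_l$ or with three $Y$'s. Call a word {\it full} if it contains all the $T_l$.

Write $\iota'(g)=\iota(g)(1+Z_g)$. If the place of $g$ is not in $J'$, then $Z_g$ is a sum of full words. For $l\in J'$, all words of $Z_{y_l}$ contain the letters of $J'\setminus\{l\}$. Let $Z_l$ be $Z_{y_l}$ with $T_l$ set equal to $0$. The shuffle relations for Magnus coefficients show that these $Z_g$ and the $Z_l$ are Lie polynomials, apart from words with two $Y$'s.

The elements $1+(\text{sum of full words})$ form an elementary abelian group. The group $F$ acts on it through the powers of $\mathrm{Ad}(1+Y)$, and
$$(\mathrm{Ad}(1+Y)-1)Z=[Y,Z](1+Y),\qquad(\mathrm{Ad}(1+Y)-1)^2Z=[Y,[Y,Z]].$$
The relators act trivially, since their exponent sums are divisible by $4$.

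Now pass from $\iota$ to $\iota'$. For $l\in J'$, the relator $r_l$ is multiplied by the conjugate of $1+[T_l,Z_l]$ by $\iota(y_l)$. By (5.2), $\iota(y_l)$ acts as an even power of $\mathrm{Ad}(1+Y)$. The change in the other relators is given by (3.1). The total change is trivial, so
$$\sum_{l\in J'}[T_l,Z_l]+[Y,Z](1+Y)=0,\qquad Z=\sum_gh(g^*,\kappa_x\iota)\,Z_g+[Y,W].\eqno(5.6)$$
Here $g$ runs over the generators at places outside $J'$, the values of $h$ are taken modulo $\la$, and $W$ is a multilinear Lie polynomial in all the $T_l$.

We have $B(\kappa_x,\kappa_x)=\sum_gh(g^*,\kappa_x\iota)\,\delta\kappa_x(g)$, summed over all generators. For $g=y_l$ with $l\in J'$, the first factor is divisible by $\la^2$, by (3.3) and (5.2). The second is divisible by $\la^{|J'|-1}$. So, using (L3) for $W$,
$$B(\kappa_x,\kappa_x)\equiv\la^{|J'|}\sum_\tau Z[\tau Y]\pmod{\la^{|J'|+1}},$$
where $\tau$ runs over the orderings of $J'$.

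The coefficient of $Y\tau Y$ in (5.6) gives $Z[\tau Y]+Z[Y\tau]=Z[\tau]$. Fix distinct $l,l'\in J'$, and sum this over the $\tau$ in which $T_l$ precedes $T_{l'}$. By (L1), the left side becomes the sum of $Z[\tau Y]$ over all $\tau$. By (L3), the right side vanishes if $|J'|\ge3$. If $|J'|=2$, it is $Z[T_lT_{l'}]$. The coefficient of $T_lT_{l'}Y$ in (5.6) shows that this equals $Z_l[T_{l'}Y]=\ep_{lx}$. \done

From now on assume, with $e$ as in the table, that
$$\text{test words of weight less than $e$ have equal coefficients modulo $2$ in $\iota y_a$ and $\iota'y_a$.}\eqno(5.7)$$
Take $x=u$ in (5.6). The coefficients of the words beginning with $T_a$, together with (L2), show the following.
$$\text{No $Z_l$ has a word with fewer than $e$ letters $Y$. If $e=2$, every word of $Z$ contains $Y$.}\eqno(5.8)$$

\st{Lemma 5.3.} {\it In Case 1 with $k\ge1$,
$$B(\kappa_u,\kappa_u)\equiv\la^{k+3}\big(\theta_2(\iota'y_a)-\theta_2(\iota y_a)\big)\pmod{\la^{k+4}}.$$}

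\st{Proof.} Here $k$ is odd and $e=2$. By (5.6) and (5.8), the polynomial $\sum T_lZ_l+YZ$ is invariant under cyclic rotation of words. So $Z[\tau_1T_a\tau_2Y]=Z_a[\tau_2YY\tau_1]$. Hence the change in $\theta_2$ is $\vartheta=\sum Z[\tau Y]$, summed over the orderings $\tau$ of $J$ in which $T_a$ precedes $T_b$.

Let $\mathcal T$ be the group with generators $t_l$ $(l\in J)$ of order $4$, all commuting except that $[t_a,t_b]$ is central of order $2$. An element of $\mathcal T$ is determined by its exponent sums $m_l\in\Z/4$ and by its Magnus coefficient $m_{ab}\in\F_2$ at $T_aT_b$. Give the ring $(\OO/2^M)[\mathcal T]$ the anti-involution which extends complex conjugation by $\bar t=t^{-1}$. Let $\mathfrak m$ be its maximal ideal.

Define $\tilde\rho$ on $F$ by $\tilde\rho(x_l)=t_l$ for $l\in J$, and $\tilde\rho=\rho$ on the other generators. Then $\tilde\rho\iota=\tilde\rho\iota'$, by the recorded data and, when $k=1$, by (5.8).

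The definition of $h$, the first formula of (3.2) and the second formula of (5.3) do not use commutativity. So they apply to $\tilde\rho$ and to the cocycle $\tilde\kappa$ dual to $u$. Write $\tilde B=B(\tilde\kappa,\tilde\kappa)=\sum_{t\in\mathcal T}b_tt$. It specializes to $B(\kappa_u,\kappa_u)$ under $t_l\mapsto\rho(x_l)$. By (5.8), all values of $\delta\tilde\kappa$ lie in $\mathfrak m^{k+2}$. Therefore
$$\tilde B-\overline{\tilde B}\in\mathfrak m^{2k+4}\subset\mathfrak m^{k+5}.\eqno(5.9)$$

For a function $G$ on $\mathcal T$, put $\langle G\rangle=\sum b_tG(t)$. Let
$$\Pi=\prod_lm_l,\qquad\Pi_j=\binom{m_j}2\prod_{l\ne j}m_l,\qquad\Pi_{ab}=m_{ab}\prod_{l\ne a,b}m_l,$$
where $\Pi$ is taken modulo $4$ and the others modulo $2$. The function $\Pi_{ab}$ is the sum of the Magnus coefficients at the orderings of $J$ in which $T_a$ precedes $T_b$. Also $\tilde B\equiv\sum_gh(g^*,\kappa_u\iota)\,\delta\tilde\kappa(g)$ modulo $\mathfrak m^{k+3}$, and the terms with $g=y_l$ drop out by (3.3). Using (L3) for $W$, we get $\langle\Pi_{ab}\rangle\equiv\vartheta\pmod\la$.

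Setting $t_l=1$ kills $\tilde B$. Indeed, $\tilde\kappa\iota$ and $\tilde\kappa\iota'$ then differ only at $y_l$, and $r_l$ contributes nothing to $h$. By inclusion and exclusion, $B(\kappa_u,\kappa_u)=\langle\prod_l(\rho(x_l)^{m_l}-1)\rangle$. So
$$B(\kappa_u,\kappa_u)\equiv\prod_l(\rho(x_l)-1)\cdot\Big(\langle\Pi\rangle+\la\sum_j\langle\Pi_j\rangle\Big)\pmod{\la^{k+4}}.\eqno(5.10)$$

Put $G^\vee(t)=G(t^{-1})$. A product of Magnus coefficients of total degree $d$ kills the $(d+1)$-st power of the augmentation ideal. Since $\Pi^\vee=-\Pi$, (5.9) gives $\langle\Pi\rangle+\overline{\langle\Pi\rangle}\equiv0\pmod{\la^3}$. It also gives $\langle G+G^\vee\rangle\equiv0\pmod\la$ for such products $G$ of degree at most $k+4$. We apply this three times, with $j\ne l$ in $J$ and $c\in J\setminus\{a,b\}$:
$$\begin{array}{c|c}G&G+G^\vee\\\hline
\Pi_j&\Pi\\[2pt]
\binom{m_j}2\binom{m_l}2\prod_{l'\ne j,l}m_{l'}&\Pi_j+\Pi_l+\Pi\\[4pt]
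m_{ab}\binom{m_c}2\prod_{l'\ne a,b,c}m_{l'}&\Pi_{ab}+\Pi_c+\Pi\end{array}$$
Thus $\langle\Pi\rangle$ is divisible by $\la$ and has even real part, so it is divisible by $2$. Moreover every $\langle\Pi_j\rangle$ is $\equiv\vartheta\pmod\la$. As $|J|$ is odd, (5.10) proves the lemma. \done

\st{Lemma 5.4.} {\it Under (5.7), $\xi(\Delta)=(-1)^{\theta_e(\iota'y_a)-\theta_e(\iota y_a)}$.}

\st{Proof.} We shall use that $t+\bar t\in\la^{j+1}\OO$ for $t\in\la^j\OO$. Write $\phi_0=\kappa_u+\la\eta$. By (5.3),
$$\Delta_{00}=B(\kappa_u,\kappa_u)+\mathrm{Tr}\big(\bar\la B(\kappa_u,\eta)\big)+2B(\eta,\eta)-\la h(\delta\eta,\delta\kappa_u)+h(P'\delta\phi_0,\delta\phi_0).\eqno(5.11)$$

Suppose that $k\ge1$. The $y_j^*$ span an isotropic space modulo $\la$. So (5.3) and (5.4) show that $B$ is Hermitian modulo $\la^{2k+1}$, hence modulo $\la^{k+2}$, and that
$$B(\phi,\psi)\equiv\la^k\sum_{j\ne l}\ep_{jl}\,\phi(x_l)\psi(x_j)\pmod{\la^{k+1}}.\eqno(5.12)$$
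In particular $\ep_{jl}=\ep_{lj}$. When $k=1$, Lemma 5.2 then shows that all the $\ep_{jl}$ are equal.

Write $\phi=\sum_{j\in J}z_j\kappa_j+\phi'$, with $z_j\in\{0,1\}$ and $\phi'$ as in (5.5). Then $B(\phi',\cdot)\equiv0\pmod{\la^{k+1}}$ and $B(\phi',\phi')\equiv0\pmod{\la^{k+2}}$. Expanding and using Lemma 5.2, we obtain
$$B(\phi,\phi)\equiv(\la^k+\bar\la^k)\sum_{j<l}\ep_{jl}z_jz_l+1_{k=1}\cdot2\ep_{ab}\sum_jz_j\pmod{\la^{k+2}}.\eqno(5.13)$$
By Lemma 5.2, (5.4) and (5.13), every term of (5.11) is divisible by $\la^{k+3}$. Together with (5.3), these formulas give $\Delta\in\KK_k$. For $k=0$ this is trivial. It remains to compute the summands which $\xi$ can see.

{\it Case 4.} Only off-diagonal positions outside row $0$ matter. By (5.12), the only one that changes is $\Delta_{\nu\nu'}\equiv\la^k\ep_{ab}\pmod{\la^{k+1}}$.

{\it Case 3.} Here $k$ is odd, and row $0$ does not matter. By (5.5), (5.12) and (5.13), only the position $(\nu,\nu)$ can change. We have $B(\phi_\nu,\phi_\nu)\equiv\la^{k+1}\ep_{ab}\pmod{\la^{k+2}}$. The term $h(P'\delta\phi_\nu,\delta\phi_\nu)$ is divisible by $\la^{2k}$, which suffices if $k\ge3$. If $k=1$, it is $\equiv2\ep_{ab}\,q(y_a^*+y_b^*)\pmod{\la^3}$, which vanishes by (5.1).

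{\it Cases 1 and 2.} By (5.8) all the $\ep_{jl}$ vanish, so every $\delta\phi$ is divisible by $\la^{k+1}$. The positions outside row $0$ do not change, and
$$\Delta_{0\mu}\equiv\la^{k+1}\sum_{j\in J}\ep_{ju}\,w_\mu(j)\pmod{\la^{k+2}}\qquad(\mu\ge1).$$
This settles Case 2. In Case 1, only $\Delta_{00}$ remains.

If $k=0$, then $\ep_{au}=\ep_{bu}$ by Lemma 5.2, and (5.11) gives
$$\Delta_{00}\equiv2\ep_{au}+2\ep_{au}\,q(y_a^*+y_b^*)\equiv2\ep_{au}\pmod{\la^3}.$$
If $k\ge1$, then (5.8) makes $\delta\kappa_u$ divisible by $\la^{k+2}$. With (5.13), the last four terms of (5.11) are therefore divisible by $\la^{k+4}$. Lemma 5.3 gives the first term. \done

\st{Lemma 5.5.} {\it Let $\mathcal C$ be a cell in $\mathcal R$. Let $\theta$ be $\theta_e$ plus any sum of coefficients of test words of weight less than $e$. Then the mean $\mathcal E$ of $1_{\mathcal C}\,(-1)^{\theta(\iota y_a)}$ over $\prod_{j\in J}\mathcal X_j$ is $O(\exp(-(\log X)^c))$.}

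\st{Proof.} Put $J_0=J\setminus\{a\}$. Take the free $\F_2$-algebra on $T_u$ and the $T_l$, $l\in J_0$, modulo the words with a repeated $T_l$ or with more than $e$ letters $T_u$. Let $\mathcal M$ be the finite $2$-group generated by $1+T_u$ and the $1+T_l$.

Let $\partial$ be the product of the operators $\ad(T_l)$, $l\in J\setminus\{a,b\}$, in some order. Put
$$z_0=\partial T_b,\qquad z_1=\partial[T_b,T_u],\qquad z_2=[z_1,T_u].$$
Then $\theta(z_e)=1$. The element $z=1+z_e$ is central in $\mathcal M$. It is a commutator, because $k\ge1$ when $e=0$. For all $t\in\mathcal M$ we have $\theta(zt)=\theta(t)+1$.

Let $S^*=\bigcup_{j\in J}\mathcal X_j$ and $y=\iota_{S^*}(y_{\pi_a})$. For $\mathbf p=(\pi_l)_{l\in J_0}$, define $\sigma_{\mathbf p}:F_{S^*}\to\mathcal M$ by $x_{\pi_l}\mapsto1+T_l$ and $u\mapsto1+T_u$, sending the other generators to $1$. By Lemma 3.1, $\theta(\iota y_a)=\theta(\sigma_{\mathbf p}y)$.

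We first remove the dependence on the choice of $y$ in its conjugacy class. Let $g\in F_{S^*}$ have exponent sum in $u$ divisible by $4$. By (5.2), the same is true of $y$. Expanding $1+g(y-1)g^{-1}$, we see that $\theta(\sigma_{\mathbf p}(gyg^{-1}))-\theta(\sigma_{\mathbf p}y)$ is a function of $O(1)$ coefficients of $y$ and $g^{\pm1}$. Each of these belongs to a word that omits some $T_l$, so it is independent of some $\pi_l$ with $l\in J_0$.

Let $\mathcal C_a$ be the set of $\mathbf p$ cut out by the recorded data which do not involve $a$. It follows that $1_{\mathcal C}(-1)^{\theta(\iota y_a)}$ is a sum of $O(1)$ terms $\Psi_g\prod_{l\in J_0}f_l$. Here $|f_l|\le1$, the function $f_l$ is independent of $\pi_l$, and
$$\Psi_g(\mathbf p,\pi_a)=1_{\mathcal C_a}(\mathbf p)\,(\pi_b/\pi_a)_4^{\,j}\,(-1)^{\theta(\sigma_{\mathbf p}(gyg^{-1}))},\qquad 0\le j\le3.$$

Apply Cauchy's inequality once for each $l\in J_0$ to remove the $f_l$. This gives
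$$|\mathcal E|^{2^{k+1}}\ll\sum_{j=0}^3\ \mathop{\mathbb E}_{\pi_a}\ \mathop{\mathbb E}_{(\pi_l^0,\pi_l^1)_{l\in J_0}}\ \prod_{\mathbf p}\Psi_g(\mathbf p,\pi_a).\eqno(5.14)$$
The product is over the vertices of the cube $\prod_l\{\pi_l^0,\pi_l^1\}$, with the factors at odd vertices conjugated. The inner mean is non-negative for every $g$. So, at the cost of a factor $4$, we may average over all $g\in F_{S^*}$.

Cubes with some $\pi_l^0=\pi_l^1$ contribute $O(\exp(-(\log X)^c))$. Fix another cube, with all its vertices in $\mathcal C_a$. Define $\sigma:F_{S^*}\to\mathcal M$ like $\sigma_{\mathbf p}$, but send both $x_{\pi_l^0}$ and $x_{\pi_l^1}$ to $1+T_l$. Then $\sum_{\mathbf p}\theta\sigma_{\mathbf p}=\theta\sigma$.

We claim that $\sigma$ factors through $G_{S^*}$. It suffices to show that $\sigma(\iota y_p)$ commutes with $T_l$ for $p\in\{\pi_l^0,\pi_l^1\}$. Only non-empty words without $T_l$ matter. The powers of $T_u$ have coefficient zero, by (5.2). The coefficient of any other such word is a sum over an even number of choices of primes. Its terms are all equal, because they are among the data defining $\mathcal C_a$. So this coefficient is zero too, which proves the claim.

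Thus $\sigma(y)$ is a Frobenius element at $\pi_a$ in an extension of $K$ with group $\mathcal M$. The average over $g$ produces the class function $f(t)=\mathbb E_{g\in\mathcal M}(-1)^{\theta(gtg^{-1})}$, which satisfies $f(zt)=-f(t)$. Since $z$ is a commutator, $f$ involves only irreducible characters of degree greater than $1$.

Multiply by the quartic symbols and by the ray class characters modulo $Q$. The mean over $\pi_a$ becomes a bounded combination of means of irreducible characters $\varrho$ of degree greater than $1$, over the primes of an interval $(t,(1+\Lambda^{-2})t]$. These are characters of a nilpotent extension $K'/K$ of bounded degree, unramified outside $Q$ and the primes of the cube. By the choice of levels, $\log d_{K'}\ll(\log t)^{3/8}$.

Nilpotent groups are monomial. So $L(s,\varrho)$ is a Hecke $L$-series, and $\zeta_{K'}(s)/(\zeta_K(s)L(s,\varrho)^2)$ is entire. Hence $L(s,\varrho)$ has no zero in the interval of Lemma C(1) for $K'$. By Lemma C(2), the mean is $O(\Lambda^2e^{-c\sqrt{\log t}})$. As $\log t$ is at least a fixed power of $\log X$, (5.14) proves the lemma. \done

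\st{Proof of Proposition 5.1.} By Lemma 5.4, on a cell the product $\xi(H(D))(-1)^{\theta_e(\iota y_a)}$ depends only on the $O(1)$ coefficients in (5.7). Expand it in characters of these coefficients and apply Lemma 5.5. Then sum over the $\exp(\Lambda^{O(1)})$ cells and over the primes outside $J$. \done

\sect{VI. Distribution of the 2-Valuations}

\st{Proposition 6.1.} {\it Let $G$ be a finite $\OO$-module. In any family, the $D$ with $\Sel(D)\cong G$ have density $\lim_{r\to\infty}\mathrm{Prob}(\mathrm{coker}\,H_r\cong G)$. For an exceptional family, $H_r$ is here conditioned to have its first row divisible by $\la$.}

\st{Proof.} Choose $M\ge2$ with $2^{M-2}G=0$. Then $\Sel(D)\cong G$ if and only if $\Sel(D)[2^{M-1}]\cong G$. By Lemma 3.2, this depends only on $H(D)$ modulo $2^{M-1}$.

A good box has at most $e^{\Lambda^{5/2}}$ classes. So Lemmas 4.1 and 4.2 and Proposition 5.1 give the limiting law of the pair $(s,H(D)\bmod 2^{M-1})$. The number $s$ has the law of a symmetric corank. Given $s$, the matrix is the reduction of a Haar-random element of $\KK_0$.

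On the other side, $H_r$ modulo $\la$ is a uniform symmetric matrix, bordered by zeros in the exceptional case. Condition on this reduction, and split off a maximal invertible block by a change of basis. The Schur complement has the same cokernel as $H_r$. It is Haar-random among the Hermitian matrices divisible by $\la$ whose size is the corank. So the two limiting laws agree. \done

\st{Lemma 6.2.} {\it As $r\to\infty$, $\mathrm{Prob}(v_2(\det H_r)=m)\to p_m$.}

\st{Proof.} Let $Z_r(t)$ be the mean of $t^{v_2(\det H_r)}$, with $Z_0=1$. Look at the first row.
\begin{itemize}
\item With probability $1/2$, its diagonal entry is a unit, and we split off a $1\times1$ block.
\item With probability $1/2-2^{-r}$, the diagonal entry is not a unit but another entry is. We split off an invertible $2\times2$ block.
\item With probability $2^{-r}$, the row is divisible by $\la$. We divide it by $\la$ and the first column by $\bar\la$, which divides the determinant by $2$.
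\end{itemize}
In each case the new matrix is Haar-random. Hence
$$(1-2^{-r}t)Z_r=\tfrac12Z_{r-1}+(\tfrac12-2^{-r})Z_{r-2}.$$
By induction,
$$Z_r(t)=\prod_{j=1}^{\lceil r/2\rceil}\frac{1-2^{1-2j}}{1-2^{1-2j}t}.$$
By Euler's identity, the limit is $\sum p_mt^m$. Taking $t=1$ gives $\sum p_m=1$. \done

\st{Proof of Theorem 1.2.} The eight classes are the families of the second kind. They have equal size asymptotically, as noted in the proof of Lemma 4.1. The cokernel of $H_r$ has order $4^{v_2(\det H_r)}$, and there are finitely many modules of a given order. So, by (2.1), Proposition 6.1 and Lemma 6.2, $m(D)$ has the law $(p_m)$ in each non-exceptional family.

In an exceptional family, the third case in the proof of Lemma 6.2 shows that $m(D)-1$ has this law. By the proof of Theorem 1.1, the quantity in question is $m_0(D)$ in both cases. \done

\st{Proof of Theorems 1.3 and 1.4.} Write $D=Ad$, where $d$ is the product of the primary primes which divide $D$ exactly once. Then $A$ is the product of a unit, a power of $\la$ and an odd square-full number. The sum of $1/NA$ over all such $A$ converges.

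So, apart from a set of arbitrarily small upper density, $\Z[i]$ is a finite disjoint union of families of the first kind. The square-free $D$ form a finite union of such families. None of these families is exceptional. Theorem 1.4 now follows from Propositions 6.1 and A, and Theorem 1.3 follows from (2.1) and Lemma 6.2. \done

\begin{center}{\large\bf References}\end{center}
\begin{description}
\item[{[Bu-Fl]}] A. Burungale and M. Flach, The conjecture of Birch and Swinnerton-Dyer for certain elliptic curves with complex multiplication, Camb. J. Math. 12 (2024); arXiv:2206.09874.
\item[{[Bu-Ti]}] A. Burungale and Y. Tian, A rank zero $p$-converse to a theorem of Gross--Zagier, Kolyvagin and Rubin, Ann. of Math. 203 (2026); arXiv:2506.03465.
\item[{[Ca-Fa-Du]}] C. Castillo, A. de Faveri and A. Dunn, Non-vanishing for quartic Hecke $L$-functions and ranks of elliptic curves, arXiv:2604.01316.
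\item[{[HB]}] D. R. Heath-Brown, The size of Selmer groups for the congruent number problem II, Invent. Math. 118 (1994), 331--370.
\item[{[Iw-Ko]}] H. Iwaniec and E. Kowalski, Analytic Number Theory, Amer. Math. Soc., 2004.
\item[{[Kl-Sa]}] A. Kling and B. Savoie, A graph-theoretic approach to computing Selmer groups of elliptic curves $y^2=x^3+bx$ over $\Q(i)$, arXiv:2410.22714.
\item[{[Lab]}] J. Labute, Classification of Demushkin groups, Canad. J. Math. 19 (1967), 106--132.
\item[{[Lee]}] J. Lee, Universality of the cokernels of random $p$-adic Hermitian matrices, arXiv:2205.09368.
\item[{[Mor]}] M. Morishita, Analogies between knots and primes, 3-manifolds and number rings, arXiv:0904.3399.
\item[{[Nom]}] K. Nomoto, Lower bound for the 2-adic valuations of central $L$-values of elliptic curves with complex multiplication, arXiv:2207.10380.
\item[{[NSW]}] J. Neukirch, A. Schmidt and K. Wingberg, Cohomology of Number Fields, 2nd ed., Springer, 2008.
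\item[{[Po-Ra]}] B. Poonen and E. Rains, Random maximal isotropic subspaces and Selmer groups, J. Amer. Math. Soc. 25 (2012), 245--269.
\item[{[Qiu-Zh]}] D. Qiu and X. Zhang, $L$-series and their 2-adic and 3-adic valuations at $s=1$ attached to CM elliptic curves, arXiv:math/0103242; see also Acta Arith. 103 (2002), 79--95.
\item[{[Reu]}] C. Reutenauer, Free Lie Algebras, Oxford Univ. Press, 1993.
\item[{[Shu]}] J. Shu, Quadratic spaces and Selmer groups of abelian varieties with multiplication, arXiv:2504.21272.
\item[{[Sil]}] J. H. Silverman, Advanced Topics in the Arithmetic of Elliptic Curves, GTM 151, Springer, 1994.
\item[{[Smi]}] A. Smith, The distribution of $\ell^\infty$-Selmer groups in degree $\ell$ twist families I, II, arXiv:2207.05674 and arXiv:2207.05143.
\item[{[Sta]}] H. M. Stark, Some effective cases of the Brauer--Siegel theorem, Invent. Math. 23 (1974), 135--152.
\item[{[Xu]}] S. Xu, Tate--Shafarevich groups in cyclic cubic extensions of equal discriminant, arXiv:2612.32072.
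\item[{[Zhao]}] C. Zhao, A criterion for elliptic curves with lowest 2-power in $L(1)$, Math. Proc. Cambridge Philos. Soc. 121 (1997), 385--400.
\end{description}
\end{document}
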